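\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\A}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\E}{\mathbb E}
\newcommand{\Count}{\mathsf{Count}}
\newcommand{\Test}{\mathsf{Test}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\indel}{indel}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\drift}{drift}

\title{Approximating Edit Distance in Linear Time\\ with Almost No Loss on Substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that estimates the edit distance between two strings of length $n$ in $O(n)$ time and polylogarithmic working space. With high probability, the estimate is at least the edit distance, and it is at most $(1+\eps)k_S+(\log n/\eps)^{O(1)}k_I$ whenever the strings can be aligned with $k_S$ substitutions and $k_I$ insertions and deletions. In $\tO(n)$ time, we also reduce the loss to $1+\eps$ on insertions and deletions that cancel locally, and we allow arbitrary substitution costs. The recent approximation scheme of OpenAI loses $1+\eps$ on all edits, but its time bound is $n^{1+o(1)}$.
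\end{abstract}

\section{Introduction}

The \emph{edit distance} $\ed(x,y)$ is the least number of substitutions and \emph{indels} (insertions and deletions) that turn a string $x$ into a string $y$. It is a standard way to compare texts and biological sequences. In the latter, substitutions are often far more common than indels.

For strings of length $n$, dynamic programming finds the distance in $O(n^2)$ time, and a polynomial improvement would refute the Strong Exponential Time Hypothesis~\cite{BI}. We ask how accurate an estimate can be when the algorithm has only as much time as it takes to read the input.

\paragraph{Prior results on approximate algorithms.}
The exact algorithm of~\cite{LMS} yields a factor of $\sqrt n$ in linear time. Batu, Erg\"un, and Sahinalp~\cite{BES} obtained $n^{1/3+o(1)}$ in $\tO(n)$ time. Andoni and Onak~\cite{AO} reached the factor $2^{O(\sqrt{\log n\log\log n})}$ in time $n\cdot 2^{O(\sqrt{\log n\log\log n})}$. In time $n^{1+\delta}$, Andoni, Krauthgamer, and Onak~\cite{AKO} obtained $(\log n)^{O(1/\delta)}$. Following~\cite{CDGKS,BR,KS}, Andoni and Nosatzki~\cite{AN} improved this to a constant depending on $\delta$. Most recently, OpenAI~\cite{OAI} obtained $1+\eps$ in time $n^{1+o(1)}$. The subsampling method of~\cite{GKKS22} can remove the superlinear overhead of such algorithms, but it moves that overhead into the approximation factor.

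Goldenberg, Kociumaka, Krauthgamer, and Saha~\cite{GKKS23} studied separate budgets of $k_S$ substitutions and $k_I$ indels. Their algorithm loses $1+\eps$ on the first budget and nothing on the second, in time $\tO(nk_I/k_S+k_Sk_I^3)$. This is near-linear only for small budgets.

\paragraph{Our result.}
We show that a loss of $1+\eps$ on substitutions is possible in linear time, however far apart the strings are. For an alignment $\A$, let $\sub(\A)$ and $\indel(\A)$ count its two kinds of edits.

\begin{theorem}\label{thm:main}
For $\eps\in(0,1]$, there is $\Lambda=O(\log n/\eps)^{94}$ with the following property. Given $x,y\in\Sigma^n$, one can compute in $O(n)$ time a number $D$ such that, with high probability,
\[
\ed(x,y)\le D\le(1+\eps)\min_{\A}\big(\sub(\A)+\Lambda\cdot\indel(\A)\big).
\]
The constant in the time bound does not depend on $\eps$. The algorithm uses $O((\log n/\eps)^4)$ words of working memory and accesses the input only through equality tests on symbols.
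\end{theorem}

The loss is thus polylogarithmic on every input, which improves both the factor and the running time of~\cite{AO}. It is $1+O(\eps)$ if indels make up at most an $\eps/\Lambda$ fraction of some optimal alignment.

At a polylogarithmic cost in time, the large coefficient can be confined to sustained movement of the alignment. Informally, $\drift_g(\A)$ is the distance that a band of radius $g$ must travel in order to keep $\A$ inside it. It equals $\indel(\A)$ when $g=0$, and it can only decrease as $g$ grows.

\begin{theorem}\label{thm:drift}
For $\eps$ and $\Lambda$ as above and any integer $g\ge0$, one can compute in time $n(g+1)(\log n/\eps)^{O(1)}$ a number $D$ such that, with high probability,
\[
\ed(x,y)\le D\le(1+\eps)\min_{\A}\big(\cost(\A)+\Lambda\cdot\drift_g(\A)\big).
\]
The working space is $(g+1)(\log n/\eps)^{O(1)}$. The same holds if indels cost $1$ and aligning $x_i$ with $y_j$ has an arbitrary nonnegative cost $c(i,j)$, supplied by an oracle.
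\end{theorem}

No triangle inequality is assumed, so the theorem covers, for instance, strings with wildcards. We have not optimized the exponents, and both results are asymptotic.

The statement one would most like is a $(1+\eps)$-approximation in linear time for \emph{all} inputs. We do not prove it. When every good alignment spends a constant fraction of its cost on drift, our guarantee is only polylogarithmic.

We give two applications. The first is a sublinear-time algorithm for the two-budget problem, which removes the term $k_Sk_I^3$ in exchange for polylogarithmic slack in $k_I$. The second concerns edit scripts whose insertions and deletions come in random order.

\subsection{Preliminaries and Notation}

We use a word RAM with read-only input and unit-cost random words. In Theorem~\ref{thm:drift}, oracle calls and arithmetic on costs take unit time. Let $n\ge2$ and $L=\lceil\log_2n\rceil$. Let $q$ be the least power of two with $q\ge CL/\eps$, where $C$ is a large absolute constant, and set
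\[
\gamma=1/q,\qquad B=q^{30},\qquad \Lambda=q^{94},\qquad \zeta=e^{-q/2}.
\]
The choice of $C$ ensures $nq^{60}\zeta\le1$. Our algorithms fail with probability at most $2\zeta$.

\paragraph{Alignments.}
Positions start at $0$. The alignment graph has vertices $(i,j)$ with $0\le i\le n$ and $j\in\mathbb Z$. Such a vertex lies in \emph{column} $i$ and has \emph{shift} $j-i$. The edges from $(i,j)$ to $(i+1,j)$ and to $(i,j+1)$ are indels. The edge to $(i+1,j+1)$ costs $c(i,j)$, which by default is the indicator of $x_i\ne y_j$. We put $c(i,j)=1$ for $j\notin[0,n)$. In Theorem~\ref{thm:drift} we truncate costs at $2$, since two indels can replace a diagonal edge. So $c(i,j)\in[0,2]$ throughout.

An \emph{alignment} is a path from $(0,0)$ to $(n,n)$. We write $\ed_a$ for the least cost of an alignment when each indel costs $a$. Thus $\ed=\ed_1$, and the minimum in Theorem~\ref{thm:main} is $\ed_\Lambda$.

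Let $\sigma_0,\dots,\sigma_m$ be the shifts of the vertices of $\A$. A \emph{$g$-guide} is an integer sequence $p_0=0,p_1,\dots,p_m$ with $|p_t-\sigma_t|\le g$ for all $t$. We define $\drift_g(\A)$ as the least variation $\sum_t|p_{t+1}-p_t|$ of a $g$-guide.

\begin{fact}\label{fct:lip}
Suppose that indels cost $a$. Adding or removing one symbol at either end of a target string changes its distance from a fixed source string by at most $a$.
\end{fact}

Indeed, an added symbol can be inserted. A removed symbol either was inserted, or was aligned with a source symbol that can now be deleted.

\paragraph{Concentration.}
Let $X$ be a sum of independent variables with values in $[0,b]$. We use the following Chernoff bounds. If $\E X\le m$, then $\Pr[X>(1+\gamma)m]\le e^{-\gamma^2m/(3b)}$. If $\E X\ge m$, then $\Pr[X\le(1-\gamma)m]\le e^{-\gamma^2m/(2b)}$.

\subsection{Techniques}

We build testers for distance thresholds that grow by a factor of $B$ per level. A tester receives an interval of $x$ and a range of shifts, which it divides into $B$ subranges. There are $\Theta(\log n/\log\log n)$ levels for fixed $\eps$, so we cannot afford even a constant overhead per level. In effect, a tester may compare just \emph{one} of about $B$ pieces of its interval with all the subranges. One sample is far too little to estimate a distance.

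We therefore ask for less. If an interval has cost $\mu$ below the threshold $r$, its tester need only accept with probability proportional to $1-\mu/r$. This requirement is affine in $\mu$. It therefore survives the choice of a random piece, no matter how unevenly the edits are spread. Repetition makes such a test reliable, and we repeat only on a tiny fraction of the input.

To find that fraction, the tester first tries to cover its interval by pieces that pass at randomly chosen shifts. If about $B$ pieces suffice, it accepts, because the range is narrow enough that jumping between these shifts is cheap. Otherwise there are $B$ disjoint pieces, each of which passes at very few shifts. The tester tries a random one of them in every subrange and verifies the few subranges that respond. Verification examines one subrange at a time, which is why we charge so much for drift.

It would be too expensive even to list the pieces. We define them by a local rule, which lets us count them and sample from them without computing most of them.

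Separating frequent from rare matches, and extending the rare matches of a sampled block, are ideas of Chakraborty, Das, Goldenberg, Kouck\'y, and Saks~\cite{CDGKS}. They treat frequent matches by the triangle inequality. We pay for changes of shift instead, as in~\cite{AKO}.

\subsection{Recent Work}

Mao and Rubinstein~\cite{MR} gave an approximation scheme with time $n^2/2^{\log^{\Omega(1)}n}$. They straighten the alignment at selected scales so that sampling becomes sound. Our verification step relies on straightness for the same reason. OpenAI's scheme~\cite{OAI} refines coarse estimates by online optimization within predicted bands. It is more accurate than our algorithm on inputs with large drift, while ours is faster, and we use no part of it. Gorbachev~\cite{Gor} points out that no known fine-grained lower bound rules out a linear-time approximation scheme.

\section{Short Overview of the Andoni--Krauthgamer--Onak Algorithm}

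We recall the approach of~\cite{AKO} to show where its overhead arises. Our proofs do not depend on this section.

Split $x$ recursively into a $b$-ary tree of intervals. For a leaf at position $i$, let $T_i(s)=c(i,i+s)$. For a node $v$ with children $v_1,\dots,v_b$, let
\[
T_v(s)=\sum_{i=1}^b\min_{s'}\big(T_{v_i}(s')+2|s-s'|\big).
\]
At the root, $T(0)$ is at least $\ed(x,y)$ and at most $\sub(\A)+O(b\log_bn)\indel(\A)$ for every $\A$. So this relaxation already places its loss on the indels.

The difficulty lies in evaluating it. The algorithm of~\cite{AKO} estimates each sum by precision sampling, accurately enough for all shifts at once. This multiplies the work by a polylogarithmic factor at each of the $\log_bn$ levels. For polylogarithmic $b$, the total overhead is a power of $n$. In the construction below, each level multiplies the work by only $1+2\gamma$.

\section{Proof of the Main Theorem}

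We prove both theorems in one framework. Fix an integer indel cost $a\ge1$ and integers $R_0\ge q$ and $1\le\alpha\le aq^{22}$. Cut the positions of $x$ into $N=\lceil n/\alpha\rceil$ \emph{atoms} of $\alpha$ consecutive positions, the last possibly shorter. From now on, an \emph{interval} $I$ is a run of consecutive atoms, and its \emph{length} $|I|$ is their number. The interval of all atoms is $U$.

If $I$ consists of positions $[i,i')$, let $d(I,s)$ be the least cost of a path from $(i,i+s)$ to $(i',i'+s)$. Then $d(U,0)=\ed_a\le2n$. The function $d(\cdot,s)$ is subadditive under concatenation and is at most $2\alpha$ on a single atom. By Fact~\ref{fct:lip},
\begin{equation}\label{eq:lip}
|d(I,s)-d(I,s')|\le2a|s-s'|.
\end{equation}

The analysis refers to a fixed \emph{reference} $(\mu,p)$, which the algorithm does not know. Here $\mu$ assigns a nonnegative weight to each atom, and $\mu(I)$ is the total weight of $I$. The function $p$ assigns an integer to each nonempty interval, with $p(U)=0$ and
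\begin{equation}\label{eq:ref}
|p(J)-p(I)|\le\frac{\mu(I)}{a\Lambda}\qquad\text{for all }J\subseteq I.
\end{equation}

Let $r^*=q^{32}aR_0$. Given an initial threshold $r_0\in[r^*,Br^*)$, define
\[
r_j=B^jr_0,\qquad u_j=(1+7\gamma)^{j+1}r_j,\qquad
R_{j+1}=B\lfloor(1-\gamma)R_j\rfloor,\qquad \eta_j=e^{jq-q^2/6}.
\]
A \emph{level-$j$ tester} is a randomized procedure $\Test_j(I,s)$ with the following two properties, for all nonempty intervals $I$ and integers $s$.
\begin{itemize}
\item \emph{Soundness.} If $d(I,s)>u_j$, it accepts with probability at most $\eta_j$.
\item \emph{Completeness.} If $|p(I)-s|\le R_j$, it accepts with probability at least
\[
\gamma\big(1-j\gamma-\mu(I)/r_j\big).
\]
\end{itemize}
Every call uses fresh randomness. The next theorem says that a level-$0$ tester is all we need.

\begin{theorem}\label{thm:engine}
Suppose that for each $r_0\in[r^*,Br^*)$ we have a level-$0$ tester with running time at most $h_0|I|$. Then in time $O(q^7(h_0+q^{15})N)$ we can compute $D$ such that, with probability at least $1-2\zeta$,
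\[
\ed_a\le D\le(1+\eps)\max\{\mu(U),r^*\}.
\]
The algorithm uses $O(q^4)$ words in addition to the space of the level-$0$ tester.
\end{theorem}

We first deduce our two results from it. In both proofs we cut an alignment at its first vertex in each column that separates two atoms. This assigns a subpath to each interval.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For later use, let $a$ be any power of two. Take $R_0=q$ and $\alpha=aq^{22}$, so that $r^*=aq^{33}$. Fix an alignment attaining $\ed_{a\Lambda}$. Let $\mu(I)$ be the cost of its subpath over $I$, with indels priced at $a\Lambda$. Let $p(I)$ be the initial shift of that subpath. Then~\eqref{eq:ref} holds.

The procedure $\Test_0(I,s)$ considers each integer $z$ with $|z-s|\le q$. In each atom of $I$, it picks a uniform position $i$ and tests whether $c(i,i+z)=1$. For this purpose a short last atom is padded with positions of cost zero. Let $X_z$ be $\alpha$ times the number of mismatches found. The procedure accepts if some $X_z$ is at most $r_0$. It takes $O(q|I|)$ time, and $\E X_z$ is the number of mismatches over $I$ at shift $z$.

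If $d(I,s)>u_0$, then~\eqref{eq:lip} gives $\E X_z\ge d(I,z)\ge(1+3\gamma)r_0$ for every $z$ considered. Since $r_0/\alpha\ge q^{11}$, the acceptance probability is at most $(2q+1)e^{-q^9/2}\le\eta_0$.

For completeness, we may assume $\mu(I)<r_0$. As $r_0<a\Lambda$, the subpath has no indels, and so $\E X_{p(I)}=\mu(I)$. By Markov's inequality, the test accepts with probability at least $1-\mu(I)/r_0$.

If $r^*\ge2n$, output $2n$. Otherwise apply Theorem~\ref{thm:engine}, which takes time $O(q^{22}N)=O(n/a)$. In either case, in time $O(1+n/a)$ and with probability at least $1-2\zeta$, we obtain
\begin{equation}\label{eq:general}
\ed_a\le D\le(1+\eps)\max\{\ed_{a\Lambda},\,aq^{33}\}.
\end{equation}
Finally, spend $O(n)$ time to replace $D$ by the minimum of $D$ and the Hamming distance. The result is still at least $\ed_a$. If $\ed_{a\Lambda}<aq^{33}$, our alignment has no indels, and the Hamming distance equals $\ed_{a\Lambda}$. Hence now
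\begin{equation}\label{eq:clean}
\ed_a\le D\le(1+\eps)\ed_{a\Lambda}.
\end{equation}
The theorem is the case $a=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drift}]
Take $a=\alpha=1$ and $R_0=q(g+1)$. Fix an alignment and a $g$-guide attaining the minimum in the statement. Let $\mu(I)$ be the cost of the subpath over $I$, plus $\Lambda$ times the variation of the guide along it. Let $p(I)$ be the value of the guide at its first vertex. Again~\eqref{eq:ref} holds.

The procedure $\Test_0(I,s)$ finds the cheapest path from the first to the last column of $I$ whose shifts all lie within $3R_0$ of $s$. It accepts if the cost is at most $r_0$. Banded dynamic programming~\cite{Ukk} does this in time $O(R_0|I|)$ and space $O(R_0)$.

If it accepts, then $d(I,s)\le r_0+6R_0\le u_0$ by Fact~\ref{fct:lip}. Conversely, suppose that $|p(I)-s|\le R_0$ and $\mu(I)<r_0$. Then the reference subpath stays within $R_0+r_0/\Lambda+g\le3R_0$ of $s$, and the test accepts. So this is a level-$0$ tester.

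Apply Theorem~\ref{thm:engine}. Also compute, in $O(nr^*)$ time, the cheapest alignment whose shifts lie in $[-r^*,r^*]$, and output the smaller value. If $\ed\le r^*$, the second value is exact. Otherwise $\mu(U)\ge r^*$, and the first value satisfies the claimed bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:engine}}

Fix $r_0$ and $j<L$, and suppose that $\Test_j$ is available. We construct $\Test_{j+1}$ in two stages. The first estimates how many level-$j$ pieces are needed to cover an interval. The second uses such estimates to search a larger range of shifts.

Since $R_0\ge q$, induction gives $B^jR_0\ge R_j\ge(1-2\gamma)^jB^jR_0\ge B^jR_0/2$. Together with $q^{32}aR_0\le r_0<q^{62}aR_0$, this implies
\begin{equation}\label{eq:scales}
2aBR_j+2\alpha\le\gamma r_j
\qquad\text{and}\qquad
\frac{r_{j+1}}{a\Lambda}\le\gamma R_j.
\end{equation}
The first inequality says that a jump across the new range is cheap compared with one piece. The second says that the reference barely moves compared with the old range.

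\subsubsection{Counting pieces locally}

Fix an interval $I$, a set $Z$ of shifts, and a positive integer $F\le q^{18}$. To \emph{query} a nonempty subinterval $J$ is to run $\Test_j(J,z)$ for $F$ independent uniform choices of $z\in Z$. The query declares $J$ \emph{good} if some run accepts, and \emph{bad} otherwise. Empty intervals are good. These answers need not be monotone under inclusion.

Consider the balanced binary tree whose root is $I$ and whose leaves are its atoms. It has depth at most $L$, and we identify its nodes with intervals. Each node $v$ defines the following experiment, which uses its own queries.

Let $[b,e)$ be the part of $v$ that remains, initially all of $v$. If it is declared good, stop. Otherwise use binary search to find $t\in[b,e)$ such that $[b,t)$ was declared good and $[b,t+1)$ was declared bad. This needs no monotonicity, since the search maintains one good and one bad prefix. Call $[b,t+1)$ a \emph{record} of $v$, remove it, and repeat. Stop in any case after $2q^2$ records. The experiment makes at most $2q^2(L+1)\le q^3$ queries.

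A node is \emph{big} if it has at least $q^2$ records. It is \emph{split} if it has a big proper descendant. A \emph{part} is a maximal node that is not split, so the parts partition $I$. Let $\cB_v$ be the list of records of $v$ if $v$ is a part, and the empty list otherwise. The union $\cB$ of these lists consists of pairwise disjoint intervals that were declared bad.

A \emph{piece} is an interval that was declared good, possibly followed by one more atom. In particular, every record is a piece.

\begin{lemma}\label{lem:cover}
For all outcomes of the queries, $I$ can be partitioned into at most $(1+\gamma)|\cB|+1$ pieces.
\end{lemma}

\begin{proof}
We claim that each part $v$ can be partitioned into at most $|\cB_v|+1$ pieces. If $v$ has fewer than $2q^2$ records, use its records and the good remainder. Otherwise $v$ is not a leaf, and neither child is big. The experiment at each child then partitions that child into at most $q^2$ pieces, for a total of at most $2q^2=|\cB_v|$.

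The number of parts is one more than the number of split nodes. A split node with no split child has a big child, and this child is a part. So there are at most $|\cB|/q^2$ such nodes. Every split node is an ancestor of one of them or is one of them. Hence there are at most $L|\cB|/q^2\le\gamma|\cB|$ split nodes.
\end{proof}

The procedure $\Count(I,Z,F)$ makes two kinds of random choices, independently of each other and of the experiments.
\begin{itemize}
\item Each node is \emph{sampled} independently with probability $q^{-24}$. The procedure accepts if the sum of $|\cB_v|$ over the sampled nodes is at most $(1+\gamma)q^6$.
\item Each node $v$ independently picks a uniform \emph{slot} $i\in\{1,\dots,B\}$. If $\cB_v$ has an $i$th member, that interval is \emph{drawn}. The procedure reports the leftmost $q$ drawn intervals, or all of them if there are fewer.
\end{itemize}
In the analysis we imagine that all experiments were performed in advance. The implementation performs only those it needs.

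\begin{lemma}\label{lem:count}
Condition on the experiments. If $|\cB|\le B$, then $\Count$ rejects with probability at most $\eta_0$. If $|\cB|\ge(1+3\gamma)B$, it accepts with probability at most $\eta_0$.

The procedure can be implemented so that the intervals it passes to $\Test_j$ have expected total length at most $Fq^{-19}|I|$. It spends $O(q|I|)$ further time plus $O(1)$ per call, and it stores $O(q^3)$ words.
\end{lemma}

\begin{proof}
The sampled sum has mean $q^6|\cB|/B$ and independent terms in $[0,2q^2]$. The first two claims follow from the Chernoff bounds and the inequality $(1-\gamma)(1+3\gamma)\ge1+\gamma$.

Call a node \emph{marked} if it is sampled or its slot is at most $2q^2$. This has probability at most $2q^{-24}$. We need $\cB_v$ only for marked $v$. That list is determined by the experiments in the subtree of the parent of $v$, or in the whole tree if $v$ is the root.

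Traverse the tree depth first, making the random choices for both children on entering their parent. Perform the experiment at a node only if the root is marked, or if the node lies in the subtree of a node with a marked child. This condition is known when the node is visited. Within such a subtree, each node passes its records and its split bit to its parent. The stack holds $O(Lq^2)$ words, and keeping the leftmost drawn intervals takes $O(q)$ time per node.

The condition at a given node involves at most $2L+3$ marks, so it holds with probability at most $q^{-23}$. The experiment at $v$ makes calls of total length at most $q^3F|v|$. The length bound follows because $\sum_v|v|\le q|I|$.
\end{proof}

\subsubsection{Raising the level of a tester}

On input $(I,s)$, let $w=\lfloor(1-\gamma)R_j\rfloor$ and
\[
Z=\{s+(2i+1-B)w:\ 0\le i<B\}.
\]
Each of these $B$ shifts is within $BR_j$ of $s$. Each integer within $R_{j+1}=Bw$ of $s$ is within $w$ of one of them. The procedure $\Test_{j+1}(I,s)$ is as follows.
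\begin{enumerate}
\item Run $\Count(I,Z,q^{18})$.
\item For every interval $J$ reported in Step~1 and every $z\in Z$, run $\Test_j(J,z)$ once.
\item Whenever a run in Step~2 accepts, run a fresh copy of $\Count(I,\{z\},q^3)$ for its shift $z$.
\end{enumerate}
It accepts if at least one call to $\Count$ accepts.

\begin{lemma}\label{lem:sound}
The procedure $\Test_{j+1}$ satisfies soundness.
\end{lemma}

\begin{proof}
Consider one call to $\Count$. All its experiments together, performed or not, involve at most $2nq^{21}$ runs of $\Test_j$. So, except with probability $2nq^{21}\eta_j$, every interval $J$ declared good has $d(J,z)\le u_j$ for some $z\in Z$. By~\eqref{eq:lip} and~\eqref{eq:scales}, every piece $P$ then satisfies
\[
d(P,s)\le u_j+2aBR_j+2\alpha\le(1+\gamma)u_j.
\]
If also $|\cB|<(1+3\gamma)B$, Lemma~\ref{lem:cover} partitions $I$ into at most $(1+5\gamma)B$ pieces. Subadditivity then gives
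\[
d(I,s)\le(1+5\gamma)(1+\gamma)Bu_j\le u_{j+1}.
\]
Therefore, when $d(I,s)>u_{j+1}$, Lemma~\ref{lem:count} shows that the call accepts with probability at most $2nq^{21}\eta_j+\eta_0$. There are at most $1+qB$ calls, and $(1+qB)(2nq^{21}+1)\eta_j\le e^q\eta_j=\eta_{j+1}$.
\end{proof}

\begin{lemma}\label{lem:complete}
The procedure $\Test_{j+1}$ satisfies completeness.
\end{lemma}

\begin{proof}
Let $|p(I)-s|\le R_{j+1}$, and put $\beta=1-(j+1)\gamma$. There is nothing to prove unless $\mu(I)<\beta Br_j$. Choose $z^*\in Z$ within $w$ of $p(I)$. By~\eqref{eq:ref} and~\eqref{eq:scales}, every nonempty $J\subseteq I$ has $|p(J)-z^*|\le R_j$. Hence
\begin{equation}\label{eq:child}
\Pr[\Test_j(J,z^*)\text{ accepts}]\ge\gamma\big(1-j\gamma-\mu(J)/r_j\big).
\end{equation}

We first show that $\Count(I,\{z^*\},q^3)$ accepts with probability at least $1-2\zeta$. If $\mu(J)\le\beta r_j$, the bound~\eqref{eq:child} is at least $\gamma^2$, so a query declares $J$ bad with probability at most $e^{-q}$. There are at most $2nq^3$ queries in the experiments. Thus, except with probability $\zeta$, every record has weight greater than $\beta r_j$. Disjointness then gives $|\cB|\le B$, and Lemma~\ref{lem:count} applies.

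Now condition on the experiments of Step~1, and let $\cB$ be their family. If $|\cB|\le B$, Step~1 accepts with probability at least $1-\eta_0\ge\gamma$, which suffices.

Otherwise let $\cB'$ consist of the leftmost $B$ members of $\cB$. Imagine that Step~2 is run on all drawn intervals, whether reported or not. Say that a node \emph{hits} if it draws a member of $\cB'$ whose test at $z^*$ accepts. Distinct nodes hit independently. Each member of $\cB'$ is drawn with probability $1/B$, and these members are disjoint. By~\eqref{eq:child}, the expected number of hits is at least
\[
\frac1B\sum_{J\in\cB'}\gamma\Big(1-j\gamma-\frac{\mu(J)}{r_j}\Big)
\ \ge\ \gamma\Big(1-j\gamma-\frac{\mu(I)}{r_{j+1}}\Big)=:\xi.
\]
Since $0<\xi\le\gamma$, some node hits with probability at least $1-e^{-\xi}\ge\xi-\gamma^2/2$.

The number of drawn members of $\cB'$ is a sum of independent indicators with total mean $1$. It exceeds $q$ with probability at most $1/q!\le\zeta$. When it does not, all these members are reported, and a hit makes Step~3 examine $z^*$. The acceptance probability is therefore at least
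\[
\xi-\gamma^2/2-3\zeta\ \ge\ \xi-\gamma^2
=\gamma\big(1-(j+1)\gamma-\mu(I)/r_{j+1}\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:work}
The intervals that $\Test_{j+1}(I,s)$ passes to $\Test_j$ have expected total length at most $(1+2\gamma)|I|$. Its remaining work takes expected time $O(q^{14}|I|)$ and $O(q^3)$ words.
\end{lemma}

\begin{proof}
Step~1 contributes at most $\gamma|I|$ by Lemma~\ref{lem:count}. In Step~2, each member of $\cB$ is reported with probability at most $1/B$ and is then tested $B$ times. The members are disjoint, so this step contributes at most $|I|$.

For Step~3, let $\pi(J)$ be the probability that $\Test_j(J,z)$ accepts for a uniform $z\in Z$. If $\pi(J)>q^{-17}$, a query in Step~1 declares $J$ bad with probability at most $e^{-q}$. So, except with probability $2nq^3e^{-q}\le\zeta$, every $J\in\cB$ has $\pi(J)\le q^{-17}$.

At most $q$ intervals are reported, and a reported $J$ causes $B\pi(J)$ acceptances in expectation. The expected number of calls in Step~3 is thus at most
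\[
qB(q^{-17}+\zeta)\le2q^{14}.
\]
By Lemma~\ref{lem:count}, each contributes expected length at most $q^{-16}|I|$. The three steps together contribute at most $(\gamma+1+2\gamma^2)|I|\le(1+2\gamma)|I|$.

Step~3 ignores the drawn intervals, so each of its tree traversals takes only $O(|I|)$ time beyond the calls. This gives the time bound. Running each call of Step~3 as soon as it is triggered gives the space bound.
\end{proof}

\subsubsection{Finalization of the proof of Theorem~\ref{thm:engine}}

Lemmas~\ref{lem:sound} and~\ref{lem:complete} give testers at all levels $j\le L$. Since calls use fresh randomness, Lemma~\ref{lem:work} bounds their expected time by $h_j|I|$, where
\[
h_{j+1}=(1+2\gamma)h_j+O(q^{14}).
\]
As $\gamma L\le1$, all the $h_j$ are at most some $h=O(h_0+q^{15})$. The recursion stores $O(q^4)$ words.

Consider the thresholds $\tau=(1+i/q)2^tr^*\le8n$, with integers $0\le i<q$ and $t\ge0$. There are at most $q^2$ of them, and consecutive ones differ by a factor of at most $1+\gamma$. Write each as $\tau=B^jr_0$ with $r_0\in[r^*,Br^*)$ and $j\le L$. Run the corresponding $\Test_j(U,0)$ independently $q^3$ times. Stop any run that exceeds $2q^2hN$ steps and treat it as rejecting. If some run accepts, make $u_j$ a candidate. Output the minimum $D$ of $2n$ and all candidates. The total time is $O(q^7hN)$.

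By soundness, $D\ge\ed_a$ except with probability $q^5\eta_L\le\zeta$.

For the upper bound, let $m=\max\{\mu(U),r^*\}$. We may assume $m<2n$. Let $\tau$ be the least threshold that is at least $m/(1-(L+1)\gamma)$. By completeness, an unstopped run at this threshold accepts with probability at least $\gamma^2$. By Markov's inequality, the time limit reduces this by at most $\gamma^2/2$. So some run accepts except with probability $(1-\gamma^2/2)^{q^3}\le\zeta$. In that case
\[
D\le\frac{(1+7\gamma)^{L+1}(1+\gamma)}{1-(L+1)\gamma}\,m\le(1+\eps)m,
\]
because $\gamma L\le\eps/C$. This proves Theorem~\ref{thm:engine}.\qed

\section{Applications}

We return to the two applications from the introduction.

\subsection{Sublinear-time approximation}

The bound~\eqref{eq:general} was obtained in time inversely proportional to the price of an indel. This lets us exploit a gap between the two budgets.

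\begin{theorem}
Let $k_I\ge1$ and $\Lambda k_I/\eps\le k_S\le n$. In time $O(\Lambda nk_I/(\eps k_S))$, one can distinguish with high probability between the following cases:
\begin{itemize}
\item some alignment has at most $k_S$ substitutions and at most $k_I$ indels;
\item no alignment has at most $(1+3\eps)k_S$ substitutions and at most $8\Lambda k_I/\eps$ indels.
\end{itemize}
\end{theorem}

\begin{proof}
Let $a$ be the largest power of two not exceeding $\eps k_S/(\Lambda k_I)$. Compute $D$ as in~\eqref{eq:general}, and accept if $D\le(1+3\eps)k_S$.

In the first case, $\ed_{a\Lambda}\le(1+\eps)k_S$ and $aq^{33}\le k_S$, so we accept. Conversely, acceptance implies $\ed_a\le(1+3\eps)k_S$. An alignment attaining $\ed_a$ then has at most $(1+3\eps)k_S$ substitutions and at most $4k_S/a\le8\Lambda k_I/\eps$ indels.
\end{proof}

There is also a sense in which the polylogarithmic loss is exceptional for every far pair. For $x\ne y$, the function $f(i)=\ln\ed_{2^i}$ is nondecreasing on $i\ge0$ and lies between $\ln\ed$ and $\ln n$. Hence
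\[
\sum_{i\ge0}\big(f(i+\log_2\Lambda)-f(i)\big)\le\log_2\Lambda\cdot\ln(n/\ed).
\]
So the linear-time estimate~\eqref{eq:clean} is within a factor of $(1+\eps)^2$ of $\ed_a$ for all but $O(\eps^{-1}\log\Lambda\cdot\log(n/\ed))$ powers of two $a$. For fixed $\eps$ and $\ed=\Omega(n)$, this excludes only $O(\log\log n)$ prices. The price $a=1$ may be one of them.

\subsection{Indels in random order}

Suppose that an alignment $\A$ has $m$ indels, and that their sequence of types is a uniformly random ordering of $m/2$ insertions and $m/2$ deletions. The strings, the locations of the edits, and the substitutions may all be chosen adversarially, even after this ordering is known.

\begin{theorem}
For every $\delta\in(0,1)$, in time $n(\log n/(\eps\delta))^{O(1)}$ one can compute $D$ such that $\ed(x,y)\le D\le(1+3\eps)\cost(\A)$ with probability at least $1-\delta-2\zeta$.
\end{theorem}

\begin{proof}
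Let $g=\lceil(\Lambda/(\eps\delta))^2\rceil$, and divide the indels into consecutive groups of $g$. At each vertex, let the guide be the shift reached at the end of the last completed group, or $0$ if there is none. This is a $g$-guide.

The net shift of a complete group is a sum of $g$ mean-zero signs with nonpositive pairwise correlations. Its expected absolute value is therefore at most $\sqrt g$, and so $\E\drift_g(\A)\le m/\sqrt g$. By Markov's inequality, $\Lambda\drift_g(\A)\le\eps m\le\eps\cost(\A)$ with probability at least $1-\delta$. Now apply Theorem~\ref{thm:drift}.
\end{proof}

Here indels may account for all of the cost. The comparison is with the given script, so $D$ is a $(1+O(\eps))$-approximation of the edit distance whenever that script is within $1+\eps$ of optimal.

\end{document}
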